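\documentclass{amsart}

\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\colim}{colim}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\ZZ}{\mathbb Z}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
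\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The construction problem for torsion in de Rham--Witt cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The de Rham--Witt cohomology of a smooth projective variety in characteristic $p$ is a coherent complex over the Raynaud ring. For $p\ge5$ we show that every torsion coherent complex in a stable range is, in a band of about $2p$ total degrees, exactly the cohomology of a smooth projective variety, up to a fixed factor coming from projective spaces. In particular every domino occurs, as does every effective torsion diagonal complex and every effective torsion coherent $F$-gauge. Each occurs as a whole cohomology object and not only as a summand. It follows that the slope spectral sequence can have a nonzero differential on any page.
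\end{abstract}

\maketitle

\section{Introduction}

The slope spectral sequence of a supersingular K3 surface has one nonzero differential, described by one of ten modules $U_1,\dots,U_{10}$. These are the simplest \emph{dominoes}. For any smooth proper $X$, Illusie--Raynaud \cite{IR83} and Ekedahl \cite{Eke84,Eke86} regard $R\Gamma(X,W\Omega_X^\bullet)$ as an object of the category $D^b_c(R)$ of coherent complexes over the Raynaud ring $R$. The torsion objects of this category account for dominoes and for crystalline torsion.

There are many such objects. Zhang \cite{Zha26a} presents dominoes by matrices over a skew polynomial ring, and explains why no list of indecomposables should be expected. Few of them have been located in geometry. The same paper finds one series, the distinguished dominoes of positive type, as summands in the cohomology of abelian varieties. This leaves the construction problem: which torsion complexes are the cohomology of a variety? We show that in a stable range they all are.

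Throughout, $k$ is an algebraically closed field of characteristic $p\ge5$.

\begin{thmletter}[Exact realization; Theorem~\ref{thm:main}]
Let $M\in D^b_c(R)$ be killed by a power of $p$. Suppose that $H^j(M)^i=0$ unless $0\le i<n$ and $i+j\ge a$. Let
\[
a\le d\le\min\{a+2p-7,\ 2a-4n-8\}.
\]
Then there are a smooth projective variety $X/k$ of dimension $d+2$ and a morphism
\[
\bigoplus_{r\ge0}\bigl((W\oplus M)(-r)[-r]\bigr)^{\oplus b_r}\longrightarrow R\Gamma(X,W\Omega_X^\bullet)
\]
in $D^b_c(R)$ that is bijective on $H^j(-)^i$ for $i+j\le d$. Here $b_r$ is the $2r$-th Betti number of $(\PP^{p-1})^n\times\PP^d$.
\end{thmletter}

Some classes like $W(-r)[-r]$ must appear, since $X$ has an ample divisor. Their multiplicities do not otherwise depend on $M$. As $b_0=1$, the torsion of $X$ in total degrees $a$ and $a+1$ is that of $M$. These two degrees are enough to hold a domino. Write $U_X^{i,j}$ for the domino attached to $H^j(X,W\Omega^i_X)\to H^j(X,W\Omega_X^{i+1})$.

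\begin{thmletter}[Dominoes; Corollary~\ref{cor:dominoes}]
Let $U^{(0)},\dots,U^{(r)}$ be arbitrary dominoes and let $a\ge4r+17$. There is a smooth projective variety $X$ with $U_X^{i,a-i}\cong U^{(i)}$ for $0\le i\le r$ and with no other nonzero domino $U_X^{i,j}$ for $i+j\le a$.
\end{thmletter}

In particular the single bidegree $(0,17)$ sees every domino. The same is true of the two other hearts that Ekedahl defines on $D^b_c(R)$. Let $h(X)$ be the complex of $F$-gauges attached to $X$, and $\widetilde H^a(X)$ its diagonal cohomology.

\begin{thmletter}[$F$-gauges and diagonal complexes; Corollary~\ref{cor:hearts}]
Let $a\ge4n+8$ be odd.
\begin{enumerate}
\item Every torsion coherent $F$-gauge with Hodge--Tate weights in $[0,n]$ is isomorphic to $H^a(h(X))$ for some smooth projective variety $X$.
\item Every torsion diagonal complex supported in internal degrees $[0,n-1]$ is isomorphic to $\widetilde H^a(X)$ for some smooth projective variety $X$.
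\end{enumerate}
\end{thmletter}

Theorem~A prescribes a complex and not only its cohomology modules, so it also prescribes higher differentials.

\begin{thmletter}[The slope spectral sequence; Corollary~\ref{cor:slope}]
Let $r\ge2$ and $a\ge4r+13$. There is a smooth projective variety whose slope spectral sequence has a differential $d_r\colon E_r^{0,a}\to E_r^{r,a-r+1}$ of rank one. No other differential $d_s$ with $s\ge2$ and source in total degree at most $a$ is nonzero.
\end{thmletter}

The proof has three parts. Finite group schemes provide only $F$-gauges of Hodge--Tate weights in $[0,1]$. In \S\ref{sec:weights} we filter an arbitrary torsion $F$-gauge by such objects, twisted by Tate twists and by the rank-two crystal of a supersingular elliptic curve. In \S\S\ref{sec:EM}--\ref{sec:model} we spread this filtration over a product of curves. The twists become cohomology classes of the base, and the graded pieces become Eilenberg--MacLane stacks in the fibres. A finite group of order prime to $p$ removes the unwanted classes. In \S\ref{sec:approx} we approximate the resulting higher stack by a smooth projective variety.

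\medskip
\noindent\textbf{Relation to prior work.}
Besides \cite{Zha26a}, dominoes have been computed for $B\alpha_p$ by Li--Yang \cite{LY26} and for superspecial abelian varieties in \cite{Zha26b}. Ekedahl \cite{Eke84} found higher differentials in the slope spectral sequence of supersingular abelian fourfolds. Carmeli--Feng \cite[\S9.1]{CF25} proved that smooth projective varieties \emph{generate} the category of $F$-gauges. Generation allows cones and retracts, so it does not say which objects are the cohomology of a variety. Cheng \cite{Che26} produced nonzero differentials on every page of the Hodge--de Rham spectral sequence, in every characteristic. Over $\mathbb C$, the construction problem for Hodge numbers was studied by Schreieder \cite{Sch15}.

Several of our tools have known antecedents. The approximation of $BG$ by projective varieties is due to Godeaux, Serre and Antieau--Bhatt--Mathew \cite{ABM21}, and \S\ref{sec:approx} extends it to towers of higher stacks. The Lefschetz argument for hypersurfaces of large degree is used, for projective varieties, in \cite{DP20}. The calculation in \S\ref{sec:EM} is in the spirit of Breen \cite{Bre78} and Mondal \cite{Mon20}. Letting classes of a base carry differentials is the mechanism behind the nilmanifold examples of \cite{BR14} and \cite{Che26}. The formula in Lemma~\ref{lem:localize} is an uncompleted version of Zhang's reconstruction from a Nygaard pair \cite[\S4.2]{Zha26a}.

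\medskip
\noindent\textbf{Scope.}
The torsion hypothesis cannot be dropped, since hard Lefschetz constrains the slopes of a projective variety. We do not know whether the bounds on $d$ are needed. The term $2p$ comes from the first Steenrod power and from a symmetric group whose order must be prime to $p$. The theorems say nothing about $p=2,3$ or about low degrees.

\medskip
\noindent\textbf{Notation and conventions.}
We put $W=W(k)$, with Frobenius $\sigma$, and $O=W(\mathbb F_{p^2})$. The Dieudonn\'e ring is $R^0=W_\sigma[F,V]/(FV-p)$. For Raynaud modules we follow \cite[\S2]{Zha26a}. Derived categories are $\infty$-categories, and varieties are connected. \emph{Torsion} means killed by a power of $p$. The letter $\Gamma$ denotes a finite group of order prime to $p$, so that taking $\Gamma$-invariants is exact.

\section{Recollections on $F$-gauges}\label{sec:recollections}

We work on the $F$-gauge side of Ekedahl's equivalence. This section fixes the dictionary and extends $F$-gauge cohomology to sheaves.

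\subsection{$F$-gauges and Raynaud complexes}
Let $A=W[u,t]/(ut-p)$, graded by $\deg u=1$ and $\deg t=-1$. A \emph{gauge} is a derived $p$-complete graded complex $N=(N^i)$ of $A$-modules. Let $N^\infty$ and $N^{-\infty}$ be the completed colimits along $u$ and $t$. An \emph{$F$-gauge} is a gauge with an isomorphism $\sigma^*N^\infty\simeq N^{-\infty}$. These form a symmetric monoidal category $\cD=D_{\mathrm{qc}}(k^{\mathrm{Syn}})$ with unit $\one$ \cite[\S4.2]{Bha22}. In it
\begin{equation}\label{eq:rhom}
\RHom(N,N')=\fib\bigl(\RHom_A^{\mathrm{gr}}(N,N')\to\RHom_W(N^{-\infty},N'^{-\infty})\bigr),
\end{equation}
where the arrow is the difference of the restrictions to the two ends. Hence torsion perfect objects are compact, and $\Ext^2$ vanishes between vector bundles.

We say that $N$ has \emph{weights in $[m,n]$} if $t\colon N^{i+1}\to N^i$ is invertible for $i<m$ and $u\colon N^i\to N^{i+1}$ is invertible for $i\ge n$. It is \emph{effective} if the first condition holds with $m=0$. The Tate twist $\one\{-1\}$ has weight $1$. We write $N\ge m$ if every $N^i$ lies in $D^{\ge m}(W)$. The \emph{Hodge cohomology} of $N$ is the cohomology of $\gr N=N\otimes_A^Lk=\bigoplus_i\gr^iN$. The functor $\gr$ is monoidal. For effective $N$ one has $\gr^0N=\cone(t\colon N^1\to N^0)$.

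\begin{theorem}[Ekedahl {\cite[II.3--5]{Eke86}}; Zhang {\cite[Theorem~A]{Zha26c}}]\label{thm:ekedahl}
There is an equivalence between $D^b_c(R)$ and the perfect objects of $\cD$. It takes $R\Gamma(X,W\Omega_X^\bullet)$ to the $F$-gauge cohomology $h(X)$. If it takes $M$ to $N$, then it takes $M(-1)[-1]$ to $N\{-1\}[-2]$, and the following hold.
\begin{enumerate}
\item If $H^j(M)^i=0$ unless $0\le i<n$ and $i+j\ge a$, then $N$ has weights in $[0,n]$ and $N\ge a$.
\item If $N\ge m$, then $M$ lies in degrees $\ge m-1$ for the diagonal $t$-structure. In particular $H^j(M)^i=0$ for $i+j<m-1$.
\end{enumerate}
\end{theorem}

Part (1) is read off from the formula for Ekedahl's functor. Part (2) holds because the $F$-gauge heart is a tilt of the diagonal heart \cite[II.1]{Eke86}; see also \cite[\S2]{Zha26b}.

\begin{lemma}\label{lem:hodge}
If $N$ is effective and has Hodge cohomology in degrees $\ge m$, then $N\ge m$.
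\end{lemma}

\begin{proof}
Put $F_i=\cone(t\colon N^{i+1}\to N^i)$. It vanishes for $i<0$, and $\gr^iN=\cone(u\colon F_{i-1}\to F_i)$. So every $F_i$ lies in $D^{\ge m}$. Their colimit is $N^\infty/p$, a Frobenius twist of $N^0/p$. By completeness $N^0\in D^{\ge m}$. The triangles defining the $F_i$ give the claim for all $N^i$.
\end{proof}

\subsection{Cyclic diagrams}
For $r\ge1$ consider diagrams of $W$-modules $N^0\rightleftarrows N^1\rightleftarrows\dots\rightleftarrows N^r$. The arrows are $u_e\colon N^{e-1}\to N^e$ and $t_e\colon N^e\to N^{e-1}$, both composites are $p$, and $N^r$ is identified $\sigma$-linearly with $N^0$. Such diagrams are the modules over a ring $\Lambda_r$, and $\Lambda_1=R^0$. Let $\Pi_i$ be the projective module generated by an element $g$ at the vertex $i$. It has $W$-basis $\dots,t^2g,tg,g,ug,u^2g,\dots$.

\begin{lemma}\label{lem:cyclic}
The $p$-complete derived category of $\Lambda_r$ is equivalent to the full subcategory of $\cD$ of objects with weights in $[0,r]$.
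\end{lemma}

\begin{proof}
The evident functor commutes with colimits and with the jointly conservative functors $N\mapsto N^i$. So it suffices to show that $\Pi_i$ corepresents $N\mapsto N^i$ in the target. As a gauge, $\Pi_i$ is a sum of free gauges of rank one, one for each turn around the cycle. The turn containing $g$ is generated in degree $i$, the later turns in degree $0$, and the earlier ones in degree $r$. In \eqref{eq:rhom}, each turn other than that of $g$ cancels against the basis vector of $\Pi_i^{-\infty}$ that generates it. What remains is $N^i$.
\end{proof}

A \emph{finite unipotent} Dieudonn\'e module is an $R^0$-module of finite length over $W$ on which $V$ is nilpotent. It is an iterated extension of copies of $\one/p$ and of the module $\mathbf k$, which is $k$ with $F=V=0$.

Since $O\otimes_{\ZZ_p}W=W\times W$, an $O$-module in $\cD$ is a pair of gauges. The $+\infty$ end of each is glued to the $-\infty$ end of the other, and $\otimes_O$ is formed gauge by gauge. By Lang's theorem there is, up to isomorphism, a unique pair $\cL$ of free rank-one gauges with weights $(1,0)$. Likewise there is a unique $\cL'$ with weights $(0,1)$. Both are invertible, and $\cL\otimes_O\cL'\simeq O\otimes\one\{-1\}$.

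\subsection{Cohomology of sheaves}\label{sec:sheaves}
All sheaves are \'etale sheaves on smooth affine $k$-schemes $T$. The Nygaard filtration makes crystalline cohomology a sheaf $T\mapsto h(T)$ of effective commutative algebras in $\cD$. By \cite[Theorem~3.3.5]{Bha22} we have, up to Frobenius twists,
\begin{equation}\label{eq:bhatt}
h(T)^0/p=\Omega_T^\bullet,\qquad h(T)^i/u=\Omega_T^{\ge i},\qquad h(T)^i/t=\tau_{\le i}\Omega_T^\bullet,\qquad \gr^ih(T)=\Omega^i_T[-i].
\end{equation}
We extend $h$ by limits to sheaves of spaces and to bounded below sheaves of spectra. The second formula shows that these limits are computed componentwise. So $\gr h$ is Hodge cohomology, and an $m$-connective sheaf of spectra has $h\ge m$. If $S$ is smooth and projective, then $h(S)$ is dualizable and $h(S\times Y)=h(S)\otimes h(Y)$ for every $Y$.

A map of sheaves is a \emph{$d$-equivalence} if the cone of the induced map on Hodge cohomology lies in total degrees $\ge d$. By Lemma~\ref{lem:hodge}, the cone of the map on $h$ is then $\ge d$.

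An $h(S)$-module $\cN$ defines a sheaf of spectra over $S$ by
\[
\cF_\cN(T\to S)=\RHom_{h(S)}(\cN,h(T)).
\]
Suppose that it is bounded below, and let $\Theta(\cN)$ be its cohomology over $S$. The functor $\Theta$ is exact, and there is a tautological $h(S)$-linear map $\cN\to\Theta(\cN)$. For $Q\in\cD$ we write $\cF_Q$ for the sheaf obtained with $S=\operatorname{Spec}k$. The K\"unneth formula gives
\begin{equation}\label{eq:theta}
\Theta(h(S)\otimes Q)=h(S)\otimes h(\cF_Q).
\end{equation}

\section{Lowering the weights}\label{sec:weights}

The aim of this section is Proposition~\ref{prop:lower}, which removes the weight-zero part of a torsion $F$-gauge in two steps. A Dieudonn\'e module alone cannot do this in the presence of dominoes, because it would have to have infinite length. Twisting by $\cL$ replaces the infinite module by a finite one.

\begin{lemma}\label{lem:localize}
Let $M\ge a$ be torsion, perfect and effective. There is a map $M\to D$ that is an isomorphism on $\gr^0$, where $D\ge a-1$ is a bounded torsion complex of $R^0$-modules whose cohomology is finitely generated over $W_\sigma[V]$. If $M$ has weights in $[0,1]$, one can take $D=M$.
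\end{lemma}

\begin{proof}
View $M$ in $D(\Lambda_r)$ for some $r$. For $2\le e\le r$, the functor $\fib(u_e)$ is corepresented by $K_e=\Pi_{e-1}/u_e\Pi_e$. This module has $k$-basis $g,tg,t^2g,\dots$, and every $u$ acts on it by zero. Since $g$ is not at the vertex $0$, the map $t_1$ is bijective on $K_e$.

Let $M\to D$ be the localization that kills the $K_e$. Then $D$ is torsion and $u_2,\dots,u_r$ are invertible on it, so $D\in D(R^0)$ by Lemma~\ref{lem:cyclic}. The fibre of $M\to D$ is built from the $K_e$ by colimits and shifts. So $t_1$ is invertible on the fibre, which is the claim about $\gr^0$.

To compute $D$, put $v=u_r\cdots u_2\colon N^1\to N^0$ and
\[
\Phi(N)=\cone\bigl(1\otimes t_1-V\otimes v\colon W_\sigma[V]\otimes_WN^1\to W_\sigma[V]\otimes_WN^0\bigr).
\]
This functor preserves colimits. It kills $K_e$, where $v=0$ and $t_1$ is bijective. If $v$ is invertible, then $\Phi(N)=N^0$, with $V$ acting by $t_1v^{-1}$. Hence $D^0=\Phi(D)=\Phi(M)$, and the remaining claims follow.
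\end{proof}

Put $\Lambda=R^0[V^{-1}]=W_\sigma[V^{\pm1}]$ and $E_m=\Lambda/p^m$. Let $N_m\subset E_m$ be the $W$-span of the elements $p^iV^j$ with $j\ge-2i$. It is stable under $V$ and $F=pV^{-1}$. It is finitely generated over $W_\sigma[V]$, and $N_m[V^{-1}]=E_m$.

\begin{lemma}\label{lem:standard}
There is an increasing sequence of $O$-linear finite unipotent Dieudonn\'e modules $P_l$ with $N_m=\colim_l\cL\otimes_OP_l$, such that each map $\cL\otimes_OP_l\to N_m$ is an isomorphism on $\gr^0$.
\end{lemma}

\begin{proof}
Right multiplication gives an action of $O$ on $N_m$. Its eigenspaces are the spans $N_{\mathrm{ev}}$ and $N_{\mathrm{odd}}$ of the even and the odd powers of $V$. In one of the two gauges the map $t$ is $V\colon N_{\mathrm{ev}}\to N_{\mathrm{odd}}$, which is bijective. After conjugating the action if necessary, this is the first gauge, and it has weight exactly $1$.

So $P=\cL^{-1}\otimes_ON_m$ is again a Dieudonn\'e module. It is the same $W$-module, with new operators
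\[
V_P=\begin{cases}pV&\text{on }N_{\mathrm{ev}},\\ V&\text{on }N_{\mathrm{odd}},\end{cases}
\qquad
F_P=\begin{cases}pV^{-1}&\text{on }N_{\mathrm{ev}},\\ V^{-1}&\text{on }N_{\mathrm{odd}}.\end{cases}
\]
In particular $V_P^2=pV^2$ is nilpotent. For $l\ge0$ let $P_l$ be the span of the $p^iV^j$ with $-2i\le j\le2l+2i$. It has finite length and is stable under $F_P$ and $V_P$, and $P=\bigcup_lP_l$. On $P/P_l$ the map $V_P$ from the odd part to the even part is bijective. Hence both gauges of $\cL\otimes_O(P/P_l)$ have weights $\ge1$, and its $\gr^0$ vanishes.
\end{proof}

\begin{proposition}[Weight reduction]\label{prop:lower}
Let $M\ge a$ be a torsion perfect object with weights in $[0,n]$, where $n\ge1$. There are triangles
\[
M_1\to M\to Q,\qquad M'\{-1\}\to M_1\to\cL\otimes_OP
\]
with the following properties. The objects $Q\ge a-1$ and $P\ge a-1$ are bounded complexes with finite unipotent Dieudonn\'e modules as cohomology, and $P$ is $O$-linear. The object $M'\ge a$ is torsion and perfect, with weights in $[0,n-1]$.
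\end{proposition}

\begin{proof}
Let $M\to D$ be as in Lemma~\ref{lem:localize}.

\emph{Step 1: a generic normal form.}
If $c\in\Lambda$ is not divisible by $p$, then $\Lambda/(p^e\Lambda+\Lambda c)$ has finite length over $W$, whereas $\Lambda/p$ does not. So every element of this quotient is killed by some $c'$ not divisible by $p$. This is the left Ore condition in $\Lambda/p^e$ for the elements not divisible by $p$, and the right Ore condition is symmetric.

Let $\Lambda'$ be the inverse limit over $e$ of the resulting localizations. It is a skew discrete valuation ring with uniformizer $p$. On torsion modules, $\Lambda'\otimes_\Lambda-$ is an exact localization functor. A finitely generated torsion module that it kills has finite length over $W$.

Since $\Lambda'$ is hereditary, $\Lambda'\otimes_\Lambda D[V^{-1}]$ is a finite direct sum of complexes $(\Lambda'/p^m)[-s]$ with $s\ge a-1$. Now $\Lambda'/p^m$ is the filtered union of its submodules $E_mc^{-1}\cong E_m$, and $\Lambda$ is noetherian. So each projection from $D[V^{-1}]$ factors through one of these submodules. We obtain a map
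\[
D[V^{-1}]\longrightarrow E=\bigoplus_\nu E_{m_\nu}[-s_\nu].
\]
Its fibre $Z\ge a-1$ has cohomology of finite length, and $V$ is invertible on $Z$.

\emph{Step 2: modification at $V=0$.}
Put $N=\bigoplus_\nu N_{m_\nu}[-s_\nu]$ and $N'=N\times_ED[V^{-1}]$. Then $N'$ is an extension of $N$ by $Z$. Its cohomology is finitely generated over $W_\sigma[V]$, and $N'[V^{-1}]=D[V^{-1}]$.

As $R^0$ is noetherian, the map $N'\to D[V^{-1}]$ lifts to $D$ once $N$ is replaced by $V^{2l}N$ with $l\gg0$. This replacement is harmless, since $V^{2l}N=NV^{2l}\cong N$. Let $Q$ be the cone of the lift $N'\to D$. Its cohomology is finitely generated over $W_\sigma[V]$ and killed by powers of $p$ and $V$, so it is finite unipotent. Multiplication by $V$ is injective on $H^{a-1}(N')$, so this module injects into $H^{a-1}(D)$. Hence $Q\ge a-1$.

\emph{Step 3: finite approximation.}
Let $M_1$ be the fibre of $M\to D\to Q$. Then $M_1\ge a$, and the maps $M_1\to N'\to N$ are isomorphisms on $\gr^0$. The object $M_1$ is compact. By Lemma~\ref{lem:standard}, the composite therefore factors through a map $M_1\to\cL\otimes_OP$ that is an isomorphism on $\gr^0$, with $P\ge a-1$ as in the statement.

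The fibre of this map is $\ge a$ and has weights $\ge1$. If $n\ge2$, its weights are at most $n$, because $\cL\otimes_OP$ has weights in $[0,2]$. If $n=1$, then $D=M$ has finite length, so $E=0$ and $P=0$. In both cases the fibre has the form $M'\{-1\}$.
\end{proof}

\section{Eilenberg--MacLane stacks}\label{sec:EM}

We identify the sheaves $\cF_Q$ for finite unipotent $Q$ and compute their cohomology up to the first Steenrod power.

Let $\cV$ be a finite-dimensional $k$-vector space, viewed as a vector group. Let $\phi\colon\cV\to\cV^{(p)}$ be a linear map that is either zero or invertible. We write
\[
G=[\cV\xrightarrow{\ f\ }\cV^{(p)}],\qquad f=F-\phi,
\]
for the complex of sheaves in degrees $0$ and $1$, and call it \emph{basic}. It computes the flat cohomology of $\ker f$, which is a power of $\alpha_p$ or of $\ZZ/p$. Put $K(G,n)=\Omega^\infty G[n]$.

\begin{lemma}\label{lem:basic}
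If $Q$ is a direct sum of finitely many copies of $\mathbf k$, or of $\one/p$, then $\cF_Q\simeq G[-1]$ for a basic $G$, naturally in $Q$.
\end{lemma}

\begin{proof}
As a gauge, $\mathbf k$ is the sum of $A/u$, generated in degree $0$, and $A/t$, generated in degree $1$. By \eqref{eq:rhom} and \eqref{eq:bhatt},
\[
\RHom(\mathbf k,h(T))[1]=\fib\bigl(\Omega_T^{\ge1}\oplus\tau_{\le0}\Omega^\bullet_T\to\Omega_T^\bullet\bigr)=\fib(F\colon\cO_T\to\cO_T).
\]
Similarly $\RHom(\one/p,h(T))[1]$ is the fibre of Frobenius minus the identity on $\Omega_T^\bullet$. Frobenius is zero on $\Omega^{\ge1}_T$, so this is $\fib(F-1\colon\cO_T\to\cO_T)$. Both computations are natural in direct sums and their endomorphisms.
\end{proof}

\begin{lemma}\label{lem:EM}
For $G$ basic and $n\ge2$, the Hodge cohomology of $K(G,n)$ is finite-dimensional in each total degree, and is $k$ in degree $0$.

Suppose that $n\ge2p$ and that $\ker f$ is $\alpha_p$ or $\ZZ/p$. Then the reduced Hodge cohomology in degrees $\le n+2p-3$ lies in degrees $n$ and $n+1$. In each of these it has dimension $2$ for $\alpha_p$ and dimension $1$ for $\ZZ/p$.
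\end{lemma}

\begin{proof}
We may assume $\dim\cV=1$. By Dold--Kan, $K=K(G,n)$ is the realization of a simplicial vector group. Its invariant forms make up a cosimplicial vector space $\omega$, whose normalization is $df\colon k\to k$ in degrees $n-1$ and $n$. By Eilenberg--Zilber,
\[
R\Gamma(K,\Omega^i)[-i]\simeq R\Gamma(K,\cO)\otimes(\wedge^i\omega)[-i].
\]

By flat descent, $R\Gamma(K,\cO)$ is computed by the $n$-fold bar construction of $\ker f$. Its dual is the iterated bar construction of the commutative augmented algebra $\cO(\ker f)^\vee$. This algebra is $k[x]/x^p$ for both groups. So $H^*(K,\cO)$ has the same dimensions as the cohomology of the space $K(\ZZ/p,n)$ with coefficients in $k$. This proves the first assertion. For $n\ge2p$, Cartan's calculation \cite{Car55} gives one class in each of the degrees $0,n,n+1$, and no further class below degree $n+2p-2$.

For $\ZZ/p$ the map $df$ is invertible, so the terms with $i>0$ vanish. For $\alpha_p$ we have $df=0$, and $\omega[-1]$ has one class in each of the degrees $n$ and $n+1$. If $2\le i<p$, then $\wedge^i\omega$ is a summand of $\omega^{\otimes i}$, so $(\wedge^i\omega)[-i]$ lies in degrees $\ge2n$. If $i\ge p$, d\'ecalage \cite[I.4.3.2]{Ill71} gives $(\wedge^i\omega)[-i]\simeq\Sym^i(\omega[1])[-2i]$. This lies in degrees $\ge n-2+2i\ge n+2p-2$.
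\end{proof}

\begin{proposition}[Hurewicz range]\label{prop:hurewicz}
For a finite unipotent Dieudonn\'e module $Q$, the cone $J(Q)$ of $Q\to h(\cF_Q)$ has Hodge cohomology in degrees $\ge2p-3$.
\end{proposition}

\begin{proof}
By exactness we may take $Q=\mathbf k$ or $Q=\one/p$. We first show that $Q\to h(\cF_Q)$ is split injective. It suffices to find a sheaf of spectra $\cF$ such that a shift of $Q$ is a summand of $h(\cF)$. Indeed, after shifting $\cF$, the inclusion $Q\to h(\cF)$ is adjoint to a map $\cF\to\cF_Q$, and so factors through $h(\cF_Q)$.

For $\one/p$, take the constant sheaf on the mod $p$ Moore spectrum. For $\mathbf k$, take the stable cofibre of the Frobenius isogeny of a supersingular elliptic curve. The part of its cohomology on which $[-1]$ acts by $-1$ is $\mathbf k[-2]$.

For an $m$-connective sheaf of spectra $\cF$, the fibre of $\Sigma^\infty\Omega^\infty\cF\to\cF$ is $2m$-connective, by the Freudenthal theorem. So for $n\gg0$, Lemma~\ref{lem:basic} identifies the Hodge cohomology of $h(\cF_Q)[-n-1]$ in degrees $\le n+2p-3$ with the reduced Hodge cohomology of $K(G,n)$. The Hodge cohomology of $Q[-n-1]$ lies in degrees $n$ and $n+1$, with exactly the dimensions found in Lemma~\ref{lem:EM}. The split injection is therefore bijective in this range. Shifting back gives the claim.
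\end{proof}

\begin{lemma}\label{lem:basechange}
Let $Y\to B$ be a $K(G,n)$-torsor with $G$ basic and $n\ge2$. If $B'\to B$ is a $d$-equivalence, then so is $Y'=Y\times_BB'\to Y$.
\end{lemma}

\begin{proof}
Write $H$ for the Hodge complex and $K=K(G,n)$. Since $H(K)$ is finite-dimensional in each degree, $H(K^m\times Y)=H(K)^{\otimes m}\otimes H(Y)$. Let $Z$ be the cone of $H(Y)\to H(Y')$, which is bounded below. As $B=Y/K$, the cone of $H(B)\to H(B')$ is the totalization of $H(K)^{\otimes\bullet}\otimes Z$. The reduced cohomology of $K$ lies in positive degrees. So the lowest nonzero cohomology group of $Z$ survives in the totalization, and its degree is at least $d$.
\end{proof}

\section{A higher stack with prescribed cohomology}\label{sec:model}

We now realize the filtration of \S\ref{sec:weights}. The base must supply classes of type $\cL$ and $\one\{-1\}$, and its Tate classes must act freely on them in our range. A symmetric power of an orbifold curve has this property.

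\subsection{The base}
Let $C$ be the smooth projective model of $w^{p+1}=z(1-z)$, with its action of $\mu=\mu_{p+1}\subset O^\times$. The quotient is $\PP^1$, so $h(C)^\mu=h(\PP^1)$. Let $\eta\colon\one\{-1\}[-2]\to h(C)^\mu$ be the class of a point of $\PP^1$.

Let $\chi\colon\mu\to O^\times$ be the inclusion or its inverse. It is nontrivial on the inertia groups at the three branch points, so the $\chi$-eigenspace of $H^1(C)$ has rank one. Since $\chi^p=\chi^{-1}$, the two gauges of this eigenspace are paired by Poincar\'e duality, and their weights add up to $1$. We choose $\chi$ so that the weights are $(1,0)$. The $\chi$- and $\chi^{-1}$-eigenspaces of $h(C)\otimes O$ are then
\[
x\colon\cL[-1]\to h(C)\otimes O,\qquad y\colon\cL'[-1]\to h(C)\otimes O.
\]
The cup product is perfect, $p+1$ is a unit, and $\Ext^2(\one\{-1\},\one)=0$. So we can choose the isomorphism $\cL\otimes_O\cL'\simeq O\otimes\one\{-1\}$ in such a way that $xy=\eta$.

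Put $g=p-1$ and $\cR=h(C^g)$. The group $\Gamma_0=\mu\wr S_g$ has order prime to $p$ and acts on $C^g$. Let $\Gamma_1=\mu\times(\mu\wr S_{g-1})$ be the stabilizer of the first factor. We view $x$, $y$ and $\eta$ as classes on that factor, and define lattices
\[
\VV_1=\Ind_{\Gamma_1}^{\Gamma_0}\chi^{-1},\qquad
\VV_2=\bigl(\Ind_{\Gamma_1}^{\Gamma_0}\ZZ_p\bigr)/\ZZ_p.
\]
The first is $O$-linear. By Frobenius reciprocity, $x$ and $\eta$ give maps
\[
x\colon\cL\to(\cR\otimes\VV_1)^{\Gamma_0}[1],\qquad
\eta\colon\one\{-1\}\to(\cR\otimes\VV_2)^{\Gamma_0}[2].
\]

\begin{lemma}\label{lem:base}
One has $\cR^{\Gamma_0}=h(\PP^g)$. The cohomology objects of the targets of $x$ and $\eta$ are vector bundles in degrees $\ge0$. The cones of the $\cR^{\Gamma_0}$-linear extensions of $x$ and $\eta$ have vector bundles as cohomology, in degrees $\ge2p-3$ and $\ge2p-5$ respectively.
\end{lemma}

\begin{proof}
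Since $g<p$, we have $\cR^{\Gamma_0}=h((\PP^1)^g)^{S_g}=h(\PP^g)$. Let $\theta$ be its hyperplane class. In the same way
\[
(\cR\otimes\VV_1)^{\Gamma_0}=\cL[-1]\otimes h(\PP^{g-1}),\qquad
(\cR\otimes\VV_2)^{\Gamma_0}=\cone\bigl(h(\PP^g)\to h(\PP^1\times\PP^{g-1})\bigr).
\]
Here $\theta$ acts as the sum of $\eta$ and the hyperplane class of $\PP^{g-1}$. On cohomology $\eta x=0$ and $\eta^2=0$. So the first object has basis $\theta^ix$ for $i\le g-1$, and the second has basis $\theta^i\eta$ for $i\le g-2$. Both linear extensions are thus surjective on cohomology. After the shifts, their kernels begin in degrees $2g$ and $2g-2$. The cones begin one degree lower.
\end{proof}

\subsection{A module over the base}
Fix $a$ and $n$. Put $S=(C^g)^n$, $\Gamma=\Gamma_0^n$ and $\cB=h(S)^\Gamma=h((\PP^{p-1})^n)$.

\begin{definition}\label{def:cell}
A \emph{cell} is a $\Gamma$-equivariant $h(S)$-module $h(S)\otimes Q_0[w-l]$ with $l\ge a-1$ and $0\le w\le2n$. Here $Q_0$ must be an equivariant summand of $Q\otimes\VV$, where $Q$ is a finite unipotent Dieudonn\'e module and $\VV$ is a $\ZZ_p[\Gamma]$-lattice such that $(h(S)\otimes\VV)^\Gamma$ has Hodge cohomology in degrees $\ge w$.
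\end{definition}

\begin{proposition}\label{prop:module}
Let $M\ge a$ be a torsion perfect object with weights in $[0,n]$. There are a finite iterated extension of cells $\cN$ and a map $M\to\cN^\Gamma$ such that the cone of $\cB\otimes M\to\cN^\Gamma$ is $\ge a+2p-5$.
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=0$ the cohomology objects of $M$ are iterated extensions of $\one/p$, and we take $\cN=M$. For $n\ge1$, choose $M_1,Q,P,M'$ by Proposition~\ref{prop:lower}. Let $S',\Gamma',\cB',\cN'$ be the data for $M'$, so that $h(S)=\cR\otimes h(S')$.

\emph{Step 1: the three pieces.} Put
\[
\cN_2=(\cR\otimes\VV_2)[2]\otimes\cN',\qquad
\mathcal P=h(S)\otimes(P\otimes_O\VV_1)[1],\qquad
\mathcal Q=h(S)\otimes Q.
\]
These are finite iterated extensions of cells, by Lemma~\ref{lem:base} and because $P\otimes_O\VV_1$ is a summand of $P\otimes_{\ZZ_p}\VV_1$. The classes $\eta$, $x$ and $1$ give maps
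\[
M'\{-1\}\to\cN_2^\Gamma,\qquad \cL\otimes_OP\to\mathcal P^\Gamma,\qquad Q\to\mathcal Q^\Gamma.
\]
Consider their $\cB$-linear extensions. The third is an isomorphism. The cone of the second is $\ge(a-1)+(2p-3)$ by Lemma~\ref{lem:base}. The cone of the first is $\ge a+2p-5$, by the same lemma and by induction.

\emph{Step 2: attaching $\mathcal P$.}
Let $b\colon\cL\otimes_OP[-1]\to M'\{-1\}$ be the boundary map of $M_1$. It is the composite of an $O$-linear map to $O\otimes M'\{-1\}$ with the trace $\operatorname{Tr}\colon O\to\ZZ_p$. Cancelling $\cL$ turns this $O$-linear map into a map $c\colon P[-1]\to\cL'\otimes M'$. Now form
\[
P\otimes_O\chi^{-1}[-2]\xrightarrow{\ c\ }(\cL'\otimes_O\chi^{-1})[-1]\otimes M'\xrightarrow{\ y\ }h(C)\otimes O\otimes M'\xrightarrow{\ \operatorname{Tr}\ }h(C)\otimes M'\to\cR\otimes\cN'.
\]
This composite is equivariant for $\Gamma_1\times\Gamma'$. Induce it to $\Gamma$, project $\Ind\ZZ_p$ to $\VV_2$, and extend $h(S)$-linearly. The result is an equivariant module map $\partial\colon\mathcal P[-1]\to\cN_2$.

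Since $xy=\eta$, the restriction of $\partial^\Gamma$ to $\cL\otimes_OP[-1]$ is $b$ followed by $M'\{-1\}\to\cN_2^\Gamma$. So if $\cN_1=\cone(\partial)$, we get a map $M_1\to\cN_1^\Gamma$ compatible with the maps of Step~1.

\emph{Step 3: attaching $\mathcal Q$.}
The composite $Q[-1]\to M_1\to\cN_1^\Gamma$ extends to an equivariant module map $\mathcal Q[-1]\to\cN_1$. Let $\cN$ be its cone. We get a map $M\to\cN^\Gamma$, and the cone of its $\cB$-linear extension is an iterated extension of the three cones in Step~1.
\end{proof}

\begin{corollary}\label{cor:stack}
In Proposition~\ref{prop:module}, assume $a\ge2n+4$, and let $Y=\Omega^\infty\cF_\cN$. Then $Y\to S$ is a finite $\Gamma$-equivariant tower of $K(G,e)$-torsors, with each $G$ basic and each $e\ge2$. There is a map
\[
\cB\otimes(\one\oplus M)\longrightarrow h(Y)^\Gamma
\]
whose cone is $\ge\min\{a+2p-5,\ 2a-4n-6\}$.
\end{corollary}

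\begin{proof}
A finite unipotent Dieudonn\'e module with $\Gamma$-action has an equivariant filtration whose layers are sums of copies of $\mathbf k$ or of $\one/p$. By Lemma~\ref{lem:basic}, $\cF_\cN$ is therefore an iterated extension of sheaves $G[e]$ with $e=l-w-1\ge a-2n-2$. This gives the tower. It also shows that $\cF_\cN$ is $(a-2n-3)$-connective.

The map in the statement is the composite
\[
\cB\otimes(\one\oplus M)\to\cB\oplus\cN^\Gamma\to\cB\oplus\Theta(\cN)^\Gamma\to h(Y)^\Gamma.
\]
The first cone is $\ge a+2p-5$ by Proposition~\ref{prop:module}. By \eqref{eq:theta} and the additivity of $J$, a cell contributes to the second cone a summand of
\[
(h(S)\otimes\VV)^\Gamma\otimes J(Q)[w-l].
\]
By Proposition~\ref{prop:hurewicz}, its Hodge cohomology lies in degrees $\ge l+2p-3$. So the second cone is $\ge a+2p-4$ by Lemma~\ref{lem:hodge}. The third arrow is induced by the zero section and by the counit $\Sigma^\infty\Omega^\infty\cF_\cN\to\cF_\cN$ over $S$. The fibre of the counit is $(2a-4n-6)$-connective by the Freudenthal theorem, which bounds the third cone.
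\end{proof}

\section{Approximation by smooth projective varieties}\label{sec:approx}

It remains to replace $Y$ by a variety. We first cover each torsor in the tower by a smooth variety whose boundary has large codimension. We then cut that variety by hypersurfaces until it misses the boundary.

A \emph{$\Gamma$-variety} is a smooth quasi-projective variety with a free action of $\Gamma$. All maps and compactifications in this section are equivariant.

\begin{lemma}[Weak Lefschetz]\label{lem:lefschetz}
Let $U$ be a $\Gamma$-variety of dimension at least $D\ge2$. Let $\overline U$ be an integral projective compactification whose boundary is empty or has codimension greater than $D$.
\begin{enumerate}
\item Let $U_1\subset U$ be the preimage of a general hypersurface section of $\overline U/\Gamma$ of large degree. Then $U_1$ is a $\Gamma$-variety, and $U_1\to U$ is a $(D-1)$-equivalence.
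\item There is a projective $\Gamma$-variety $X\subset U$ of dimension at least $D$ such that $X\to U$ is a $(D-1)$-equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cO(1)$ be very ample on $\overline U/\Gamma$. We claim that every vector bundle $\cE$ on $U$ satisfies $H^q(U,\cE(-m))=0$ for $q<D$ and $m\gg0$. By pushing forward to $U/\Gamma$, we may assume that $\Gamma$ is trivial.

The punctured cone over $U$ is smooth and open in the affine cone over $\overline U$, and its complement has codimension greater than $D$. In this situation Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA2} says that the $q$-th direct image of a vector bundle is coherent for $q<D$. So $\bigoplus_mH^q(U,\cE(m))$ is a finitely generated graded module, which proves the claim.

Choose $e$ such that $H^q(U,\Omega^i_U(-m))=0$ for all $i$, all $q<D$ and all $m\ge e$. Take $U_1$ general of degree $e$. It is smooth and connected by Bertini's theorems. Consider the exact sequences
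\[
0\to\Omega_U^i(-e)\to\Omega^i_U\to\Omega^i_U|_{U_1}\to0,\qquad
0\to\Omega^{i-1}_{U_1}(-e)\to\Omega_U^i|_{U_1}\to\Omega^i_{U_1}\to0.
\]
Induction on $i$ gives $H^q(U_1,\Omega^i_{U_1}(-m))=0$ for $q+i<D-1$ and $m\ge e$. The same two sequences then give (1).

For (2), iterate (1) until the boundary is empty. Each step lowers the dimensions of both $U$ and the boundary by one.
\end{proof}

\begin{proposition}\label{prop:torsor}
Let $S$ be a projective $\Gamma$-variety of dimension $D\ge2$. Let $Y\to S$ be an equivariant $K(G,n)$-torsor, with $G$ basic and $n\ge2$. Then there are a projective $\Gamma$-variety $X$ of dimension at least $D$ and a $(D-1)$-equivalence $X\to Y$.
\end{proposition}

\begin{proof}
Choose a very ample line bundle $L$ on $S$, pulled back from $S/\Gamma$, such that for all $m\ge1$ and all $i$
\begin{equation}\label{eq:serre}
H^q(S,L^m)=0\quad(q>0),\qquad H^q(S,\Omega_S^i\otimes L^{-m})=0\quad(q<D).
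\end{equation}
Choose invariant sections $s_0,\dots,s_N$ generating $L$, with $N>n$.

\emph{Step 1: a positive resolution.}
The Koszul complexes on the $s_j$ and on the $s_j^p$ give resolutions $\cV\otimes\cO\to\cE^\bullet$ and $\cV^{(p)}\otimes\cO\to\cE'^\bullet$, where
\[
\cE^i=\bigoplus_{|I|=i+1}\cV\otimes L^{i+1},\qquad \cE'^i=\bigoplus_{|I|=i+1}\cV^{(p)}\otimes L^{p(i+1)}.
\]
Write $\partial$ for their differentials and put $s_I=\prod_{j\in I}s_j$. The formula $f(z)_I=F(z_I)-s_I^{p-1}\phi(z_I)$ extends $f$ to an additive chain map. So $G$ is quasi-isomorphic over $S$ to the complex with terms $\mathcal T^i=\cE^i\oplus\cE'^{i-1}$ and differential $\delta(z,w)=(\partial z,f(z)-\partial w)$.

By \eqref{eq:serre}, the class of $Y$ is represented by a cocycle $(\alpha,\beta)\in H^0(S,\mathcal T^{n+1})$. By averaging we may take it to be invariant. Put
\[
U=\{(z,w)\in\mathcal T^n:\ \partial z=\alpha,\ f(z)-\partial w=\beta\}.
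\]
By Dold--Kan, $Y$ is the realization of a simplicial scheme $Y_\bullet$ with $Y_0=U$. Each $Y_m$ is the total space over $U$ of a sum of copies of the $\mathcal T^i$, hence of a sum of positive powers of $L$. The degeneracy $U\to Y_m$ is the zero section.

\emph{Step 2: the geometry of $U$.}
Put $Z=\ker(\partial|\cE^n)$ and $Z'=\ker(\partial|\cE'^{n-1})$. The equation $\partial z=\alpha$ defines a torsor over $S$ under the vector bundle $Z$. On this torsor $\partial(f(z)-\beta)=0$, so $U$ is a torsor over it under $Z'$. Hence $U$ is a $\Gamma$-variety of dimension $D+c$, where
\[
c=\operatorname{rank}Z+\operatorname{rank}Z'=\operatorname{rank}\cE'^{n-1}.
\]

The equations $f(z)=\beta+\partial w$ are monic in the coordinates of $z$. So $w$ defines a finite surjection from $U$ to the total space of $\cE'^{n-1}\cong(L^{pn})^{\oplus c}$. That total space is the complement of the vertex $\PP^{c-1}$ in the projective join of $S$ with $\PP^{c-1}$. The normalization of the join in the function field of $U$ is a compactification of $U$ whose boundary has codimension $D+1$.

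\emph{Step 3: vanishing on $U$.}
We claim that $H^q(U,\Omega^i_U\otimes L^{-m})=0$ for $q<D$, $m\ge1$ and all $i$. By Step~2, the pushforward of $\Omega^i_U$ to $S$ has an exhaustive filtration with graded pieces $\Omega_S^{j}\otimes\mathcal G$. Here $\mathcal G$ is a tensor product of symmetric and exterior powers of $Z^\vee$ and $Z'^\vee$.

Dualizing the Koszul complex gives an exact sequence
\[
0\to Z^\vee\to(\cE^{n-1})^\vee\to\dots\to(\cE^0)^\vee\to\cV^\vee\otimes\cO\to0,
\]
and there is a similar one for $Z'^\vee$. Pass to the associated cosimplicial bundles and apply the symmetric and exterior powers termwise. As the sequences are locally split, this gives a right resolution of $\mathcal G$ by sums of nonpositive powers of $L$. The claim now follows from \eqref{eq:serre}.

\emph{Step 4: conclusion.}
Grade the pushforward of $\Omega^i_{Y_m}$ to $U$ by the scaling action on the fibres. The part of degree zero is $\Omega_U^i$. The other parts are filtered by sums of bundles $\Omega_U^j\otimes L^{-m'}$ with $m'\ge1$. By Step~3, each $U\to Y_m$ is a $(D-1)$-equivalence. Totalizing shows that $U\to Y$ is one as well. Now apply Lemma~\ref{lem:lefschetz}(2) to $U$.
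\end{proof}

\begin{theorem}[Approximation]\label{thm:approx}
Let $\Gamma$ act on a smooth projective variety $S$. Let $Y\to S$ be a finite equivariant tower of $K(G,n)$-torsors, with each $G$ basic and each $n\ge2$. For every $e\ge1$ there are an integer $N\ge e$, a smooth projective variety $X$ of dimension at least $e$, and a map $h(Y)^\Gamma\otimes h(\PP^N)\to h(X)$ whose cone is $\ge e$.
\end{theorem}

\begin{proof}
Put $D=e+1$. Let $\PP^N$ be the projectivization of a sum of many copies of the regular representation of $\Gamma$. Then $N\ge D$, and the locus $U\subset S\times\PP^N$ on which $\Gamma$ acts freely has complement of codimension greater than $D$. By depth, $U\to S\times\PP^N$ is a $D$-equivalence. Lemma~\ref{lem:lefschetz} gives a projective $\Gamma$-variety $X_0$ of dimension at least $D$ with an $e$-equivalence $X_0\to S\times\PP^N$.

Write the tower as $Y=Y_r\to\dots\to Y_0=S$. Suppose that $X_{i-1}\to Y_{i-1}\times\PP^N$ has been constructed. By Lemma~\ref{lem:basechange}, the map $X_{i-1}\times_{Y_{i-1}}Y_i\to Y_i\times\PP^N$ is an $e$-equivalence. Proposition~\ref{prop:torsor}, applied to its source, gives the next variety $X_i$.

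Put $X=X_r/\Gamma$. Then $h(X)=h(X_r)^\Gamma$, and $\Gamma$ acts trivially on $h(\PP^N)$. Taking invariants gives the map.
\end{proof}

\section{The realization theorems}\label{sec:realization}

We first prove Theorem~A in terms of $F$-gauges, and then specialize it.

\begin{theorem}\label{thm:main}
Let $M\ge a$ be a torsion perfect $F$-gauge with weights in $[0,n]$. Let $a\le d\le\min\{a+2p-7,\ 2a-4n-8\}$, and put $\PP=(\PP^{p-1})^n\times\PP^d$. There are a smooth projective variety $X$ of dimension $d+2$ and a map
\[
(\one\oplus M)\otimes h(\PP)\longrightarrow h(X)
\]
whose cone is $\ge d+2$. In particular Theorem~A holds.
\end{theorem}

\begin{proof}
The inequalities give $a\ge4n+8$. So Corollary~\ref{cor:stack} applies, and gives a map $\cB\otimes(\one\oplus M)\to h(Y)^\Gamma$ with cone $\ge d+2$. Apply Theorem~\ref{thm:approx} to $Y$ with $e=d+2$. The inclusion of $h(\PP^d)$ as a summand of $h(\PP^N)$ has cone $\ge2d+2$. Composing, we get the required map to a variety of dimension at least $d+2$.

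While the dimension $D$ exceeds $d+2$, replace the variety by a hypersurface section of large degree. This is a $(D-1)$-equivalence by Lemma~\ref{lem:lefschetz}(1), so the cone stays $\ge d+2$.

For Theorem~A, part (1) of Theorem~\ref{thm:ekedahl} shows that the given complex satisfies our hypotheses. Part (2) shows that the cone has $H^j(-)^i=0$ for $i+j\le d$.
\end{proof}

\begin{corollary}\label{cor:dominoes}
Theorem~B holds.
\end{corollary}

\begin{proof}
Apply Theorem~A to $M=\bigoplus_iU^{(i)}(-i)[i-a]$, with $n=r+2$ and $d=a+1$. The dominoes in question depend only on the groups in total degrees at most $a+1$. The summands $W(-s)[-s]$ carry no domino, and the summands $M(-s)[-s]$ with $s\ge1$ begin in total degree $a+2$.
\end{proof}

\begin{corollary}\label{cor:hearts}
Theorem~C holds.
\end{corollary}

\begin{proof}
Place the given object in degree $a$, and apply Theorem~\ref{thm:main} with $d=a$. The cone is $\ge a+2$. By Theorem~\ref{thm:ekedahl}(2) it also lies in diagonal degrees $\ge a+1$. So the map is an isomorphism on $H^a$ and on $\widetilde H^a$. For both $t$-structures $h(\PP)$ lies in even degrees. As $a$ is odd, only the untwisted copy of the given object contributes in degree $a$.
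\end{proof}

\begin{corollary}\label{cor:slope}
Theorem~D holds.
\end{corollary}

\begin{proof}
The elementary domino $U_0$ is $\prod_{m\ge0}kV^m\to\prod_{m\ge0}k\,dV^m$, and its differential is bijective. Its basis vector $dV^0$ is killed by $F$, $V$ and the differential. So there is a map $U_0(-1)\to U_0$ that sends the generator to $dV^0$ and factors through $k(-1)$. Two consecutive maps of this form compose to zero. We obtain a complex
\[
M=\bigl[U_0(-r+1)\to\dots\to U_0(-1)\to U_0\bigr],
\]
with the last term placed in degree $a$. It lies in total degrees $a$ and $a+1$.

Its cohomology modules are $U_{-1}(-r+1)$ at the left end, $U_1$ at the right end, and the $U_0(-i)$ in between. So the $E_2$-page of its slope spectral sequence consists of two copies of $k$, in bidegrees $(0,a)$ and $(r,a-r+1)$. The abutment is zero, because each term of $M$ has a bijective differential. Hence $d_r$ is an isomorphism between these two groups.

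Apply Theorem~A with $n=r+1$ and $d=a+1$. The map of slope spectral sequences is bijective on $E_1$ in total degrees at most $a+1$. By induction on the page, it stays bijective in degrees at most $a$ and injective in degree $a+1$. So the differentials of $X$ that start in degrees at most $a$ are those of $M$.
\end{proof}

\begin{thebibliography}{ABM21}

\bibitem[ABM21]{ABM21}
B.~Antieau, B.~Bhatt and A.~Mathew, \emph{Counterexamples to Hochschild--Kostant--Rosenberg in characteristic $p$}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[Bha22]{Bha22}
B.~Bhatt, \emph{Prismatic $F$-gauges}, lecture notes, 2022.

\bibitem[BR14]{BR14}
L.~Bigalke and S.~Rollenske, \emph{Erratum to: The Fr\"olicher spectral sequence can be arbitrarily non-degenerate}, Math. Ann. \textbf{358} (2014).

\bibitem[Bre78]{Bre78}
L.~Breen, \emph{Extensions du groupe additif}, Publ. Math. IH\'ES \textbf{48} (1978).

\bibitem[Car55]{Car55}
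H.~Cartan, \emph{Alg\`ebres d'Eilenberg--MacLane et homotopie}, S\'eminaire Henri Cartan \textbf{7} (1954--55).

\bibitem[CF25]{CF25}
S.~Carmeli and T.~Feng, \emph{Prismatic Steenrod operations and arithmetic duality on Brauer groups}, arXiv:2507.13471.

\bibitem[Che26]{Che26}
K.~Cheng, \emph{The Hodge-to-de Rham spectral sequence can be arbitrarily non-degenerate in positive characteristic}, arXiv:2610.35243.

\bibitem[DP20]{DP20}
R.~van Dobben de Bruyn and M.~Paulsen, \emph{The construction problem for Hodge numbers modulo an integer in positive characteristic}, arXiv:2002.07733.

\bibitem[Eke84]{Eke84}
T.~Ekedahl, \emph{On the multiplicative properties of the de Rham--Witt complex.~I}, Ark. Mat. \textbf{22} (1984).

\bibitem[Eke86]{Eke86}
T.~Ekedahl, \emph{Diagonal complexes and $F$-gauge structures}, Hermann, Paris, 1986.

\bibitem[Ill71]{Ill71}
L.~Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

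\bibitem[IR83]{IR83}
L.~Illusie and M.~Raynaud, \emph{Les suites spectrales associ\'ees au complexe de de Rham--Witt}, Publ. Math. IH\'ES \textbf{57} (1983).

\bibitem[LY26]{LY26}
S.~Li and Y.~Yang, \emph{On de Rham--Witt cohomology of classifying stacks}, arXiv:2604.03062.

\bibitem[Mon20]{Mon20}
S.~Mondal, \emph{Dieudonn\'e theory via cohomology of classifying stacks}, arXiv:2002.05413.

\bibitem[Sch15]{Sch15}
S.~Schreieder, \emph{On the construction problem for Hodge numbers}, Geom. Topol. \textbf{19} (2015).

\bibitem[SGA2]{SGA2}
A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Zha26a]{Zha26a}
Y.~Zhang, \emph{Higher dimensional dominoes in de Rham--Witt cohomology}, arXiv:2607.26323.

\bibitem[Zha26b]{Zha26b}
Y.~Zhang, \emph{Harder--Narasimhan filtration of torsion $F$-gauges}, arXiv:2609.27089.

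\bibitem[Zha26c]{Zha26c}
Y.~Zhang, \emph{The stacky approach to de Rham--Witt cohomology}, arXiv:2610.28149.

\end{thebibliography}

\end{document}
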